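# Excitation spectrum of the mean-field Bose gas in exponentially large volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bosons of density $\rho$ on a torus of side $L$, interacting through a smooth, positive and positive definite potential with coupling constant $1/\rho$. Dereziński and Napiórkowski proved that the low-lying energy-momentum spectrum is given by the Bogoliubov approximation if $L\ll\rho^{1/(3d+6)}$. We prove this for $L\le\exp(\rho^a)$, with some $a>0$, in dimensions $d=2,3$. For $d=1$ we reach $L\le\rho/(\log\rho)^C$, which is optimal up to the logarithm. The comparison holds eigenvalue by eigenvalue in every momentum sector, with a small relative error. In particular it determines the spectral gap, which is of order $1/L$.

## 1. Introduction

According to Bogoliubov [4], the low excited states of a weakly interacting Bose gas consist of independent quasiparticles whose energy is linear at small momenta. This linear part of the spectrum becomes visible only in a large box. Rigorous results on the excitation spectrum, however, have been restricted to small boxes. The errors in the known estimates grow with the volume, whereas the energy of the lowest phonon decreases like $1/L$.

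The aim of this paper is to remove most of this restriction for the model of [10] and of Part III of the thesis [20]. In dimensions two and three, all powers of $L$ in the error bound for the excitation energies are replaced by powers of a logarithm.

Section 2 states the result and compares it with earlier work. Section 3 contains the proofs. We end with a short summary.

## 2. Formulation and discussion of the main result

### 2.1. Setup

Let $d\in\{1,2,3\}$. We fix a non-zero even Schwartz function $v$ on $\mathbb R^d$ such that
$$v(x)\ge0,\qquad \hat v(p):=\int v(x)e^{-ipx}dx\ge0 .$$
Let $\Lambda$ be the torus of side $L\ge1$, let $\Lambda^*=\frac{2\pi}L\mathbb Z^d$, and let $v^L$ be the periodization of $v$. With $\rho=N/L^d$, the mean-field Hamiltonian on $L^2_{\rm s}(\Lambda^N)$ is
$$H_N=-\sum_{i=1}^N\Delta_i+\frac1\rho\sum_{i<j}v^L(x_i-x_j).\tag{2.1}$$
Its ground state energy is $E_N$. We denote by $K_N^1(p)\le K_N^2(p)\le\dots$ the eigenvalues of $H_N-E_N$ with total momentum $p\in\Lambda^*$. They are counted with multiplicity, and the ground state is omitted.

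### 2.2. Excitation spectrum in the Bogoliubov approximation

Set
$$e_k=|k|\sqrt{|k|^2+2\hat v(k)},\qquad E_{\rm Bog}=-\frac12\sum_{k\in\Lambda^*\setminus\{0\}}\big(|k|^2+\hat v(k)-e_k\big).$$
On the bosonic Fock space $\mathcal F$ over $l^2(\Lambda^*\setminus\{0\})$ consider $H_b=\sum_k e_kb_k^\dagger b_k$. Its eigenvalues with momentum $p$, the vacuum omitted, are $K^1_{\rm Bog}(p)\le K^2_{\rm Bog}(p)\le\dots$. The critical velocity in this approximation is $c_{\rm Bog}=\inf_{k\in\mathbb R^d\setminus\{0\}}e_k/|k|>0$.

### 2.3. Main result

Put $\rho_*=\rho$ if $d=2,3$, and $\rho_*=\rho/L$ if $d=1$.

**Theorem 2.1.** *There is a constant $C_*$, depending only on $v$ and $d$, with the following property. Let $N\ge2$, $L\ge1$, $\kappa\ge2$, and assume that*
$$\delta:=(\kappa+\log N)^{C_*}\rho_*^{-1/2}\le1 .$$

1. *The ground state energy satisfies*
$$\big|E_N-\tfrac12\hat v(0)(N-1)-E_{\rm Bog}\big|\le(\kappa+\log N)^{C_*}L^d/\rho .$$
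2. *For all $p$ and $j$ with $\min\big(K_N^j(p),K^j_{\rm Bog}(p)\big)\le\kappa$,*
$$\big|K_N^j(p)-K^j_{\rm Bog}(p)\big|\le\delta\,K^j_{\rm Bog}(p).$$

**Corollary 2.2.** *Let $d=2,3$ and $0<\alpha<1/2$. There is $a>0$ such that the following holds for large $\rho$ and all $1\le L\le\exp(\rho^a)$.*

1. *If $\min\big(K_N^j(p),K^j_{\rm Bog}(p)\big)\le\rho^a$, then $|K_N^j(p)/K^j_{\rm Bog}(p)-1|\le\rho^{-\alpha}$.*
2. *For every $p$ we have $K_N^1(p)\ge\min\big(\rho^a,(1-\rho^{-\alpha})c_{\rm Bog}|p|\big)$.*
3. *The spectral gap of $H_N$ equals $\frac{2\pi}L\sqrt{2\hat v(0)}\,\big(1+O(\rho^{-\alpha})+O(L^{-2})\big)$.*

**Remark 2.3.** For $d=1$ the parameter $\rho_*$ has to be large. Multiplying the ground state by $\exp(2\pi i\sum_jx_j/L)$ gives an eigenvector of momentum $2\pi\rho$ and excitation energy $4\pi^2\rho_*$. On the other hand, $K^1_{\rm Bog}(2\pi\rho)\ge2\pi c_{\rm Bog}\rho$. So the Bogoliubov approximation fails at bounded energies if $\rho\to\infty$ with $L\ge c\rho$.

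The excitation spectrum for $L=1$ was obtained by Seiringer [24]. Extensions and higher order expansions in a fixed volume can be found in [14, 18, 23, 6].

The closest earlier result is that of Dereziński and Napiórkowski [10], which is the main theorem of [20]. Its error at excitation energy $K$ is $CN^{-1/2}L^{d/2+3}(K+L^d)^{3/2}$. This is small only if $L\ll\rho^{1/(3d+6)}$, that is, $L\ll\rho^{1/15}$ in three dimensions. To our knowledge this was the largest range known for the model (2.1). That theorem needs only $v,\hat v\in L^1$ in place of the Schwartz condition, and it allows any $d$. For bounded $L$, the earlier results are sharper than ours.

For dilute gases the spectrum is known in the Gross–Pitaevskii regime [3], and in boxes that are larger by a small inverse power of the gas parameter [8]. Results in the thermodynamic limit concern other quantities. These include the ground state energy at high density [13], condensation and depletion of dilute gases [22], the Hartree dynamics [12], and the first perturbative correction to the phonon velocity [11]. Part 2 of Corollary 2.2 is a finite-volume form of the positivity of the critical velocity discussed in [9].

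We use the following case of [10, Theorem 1.1]; see also [24].

**Fixed volume.** *For $L=1$ and all large $N$,*
$$\big|E_N-\tfrac12\hat v(0)(N-1)-E_{\rm Bog}\big|\le CN^{-1/2},\qquad K_N^1(p)\ge1\ \text{ for all }p.\tag{2.2}$$
The second statement holds because, by that theorem, $K_N^1(p)\le1$ would imply $K_N^1(p)\ge K^1_{\rm Bog}(p)-CN^{-1/2}\ge4\pi^2-CN^{-1/2}$.

### 2.4. Outline of the proof

We first show that a local deviation of the density costs energy, uniformly in $L$. This rests on a Bochner identity in the spirit of [2]. An exponential weight argument, modelled on those of Agmon [1] and Herbst (see [17]), then confines all low-lying states to configurations with nearly constant density.

On these configurations we construct a very accurate positive solution $\Psi$ of the Schrödinger equation. Its logarithm is a polynomial in the density, as in the formal theory of Bogoliubov and Zubarev [5]. Solving for the logarithm of a ground state in summable norms goes back to Kirkwood and Thomas [16]. Dividing by $\Psi$ removes the extensive part of the energy.

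The remaining Dirichlet form is close to $\sum_k e_kA_k^\dagger A_k$. The $A_k$ commute with one another and satisfy the canonical commutation relations approximately. Related commutator identities yield spectral gaps in [7].

Finally, we adjoin free bosons $b_k$ and rotate the $A_k$ into the $b_k$. Every low eigenvalue changes only by a factor close to one. This step was suggested by the comparison of diffusion operators with Gaussian ones in [15, 19].

## 3. Proofs of the theorem and corollary

### 3.1. Miscellanea

In the proof $N$ may be real, $\rho=N/L^d$, and $\ell$ is an integer with
$$\ell\ge C_0,\qquad N\le e^\ell,\qquad\rho_*\ge\ell^{C_0}.\tag{3.1}$$
Constants $c,C$ depend only on $v$ and $d$. The large constant $C_0$ is chosen last.

We write $a\lesssim b$ if $a\le\ell^Cb$. A quantity is *negligible*, written ${\rm negl}$, if it is $O(e^{-m\ell})$ for every $m$, uniformly in all other parameters. Multiplication by $N^C$ preserves this property. We set
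$$\theta=\ell^{-10},\qquad\nu=\ell^4L,\qquad\langle k\rangle=1+|k| .$$
Note that $e_k$ is comparable to $|k|\langle k\rangle$, that $L^{2-d}\le\rho/\rho_*$, and that $\nu/N\le\ell^4/\rho$.

The letter $n$ denotes an integer with $|n-N|\le\nu$. The operator $H_n$ is (2.1) with $n$ particles and the same coupling $1/\rho$, and $E_n$ is its ground state energy. For a configuration $X=(x_i)$, we write $X+x$ and $X-x_j$ for the configurations with a particle added or removed. The density fluctuation of $X$ is the measure
$$\xi=\xi_X=\frac1\rho\sum_i\delta_{x_i}-1 .$$
Its mean value is $\bar\xi=n/N-1$, and $\xi(g)=\int g\,\xi$.

Fix a smooth $\chi\ge0$ with $\int\chi=1$, supported in the interior of $\square=[-\frac14,\frac14]^d$. Put $\chi_z=\chi(\cdot-z)$ and
$$|\xi|_*=\sup_{z\in\Lambda,\,k\in\Lambda^*}\langle k\rangle^{-1}|\xi(\chi_ze^{ikx})| .$$
A function $\mathfrak m\ge0$ is called *tame* if $\mathfrak m(x)\le C\int_{|y-x|\le C}\mathfrak m(y)dy$ for all $x$. Sums, squares and convolutions with positive measures preserve tameness. If $1+\xi\ge0$ and $|\xi|_*\le1$, then $1+\xi$ has bounded mass on unit balls. Hence, for tame $\mathfrak m$,
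$$\int(1+\xi)\,\mathfrak m\le C\|\mathfrak m\|_{L^1}.\tag{3.2}$$

In the next two lemmas $q(F)=\|QF\|^2$ is a closed form with discrete spectrum, and $\Pi$ is its spectral projection onto $[0,10\ell]$. Functions act by multiplication both on $F$ and on $QF$. The multipliers $e^{t\varphi}$ and $\psi$ are assumed to preserve the form domain. To *restrict* $q$ to a set means to keep the vectors of its form domain that vanish outside this set.

**Lemma 3.1.** *Let $\varphi$ be real and bounded, and put $Q_t=e^{-t\varphi}Qe^{t\varphi}$. Suppose that, for all $F$ and $|t|\le1/\eta$,*
$$|\langle F,\varphi F\rangle|\le\eta\big(\|F\|^2+q(F)\big),\qquad\|(Q_t-Q)F\|\le\tfrac1{10}\big(\|F\|+\|QF\|\big).\tag{3.3}$$
*Then $\|\mathbb 1(|\varphi|\ge\ell^2\eta)\Pi\|$ is negligible.*

*Proof.* Let $m(t)$ be the largest eigenvalue of $\Pi e^{2t\varphi}\Pi$, let $F$ be a corresponding normalized eigenvector, and put $G=e^{t\varphi}F$. Then
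$$\tfrac12q(G)-\|G\|^2\le{\rm Re}\langle Q_tG,Q_{-t}G\rangle={\rm Re}\,q(e^{2t\varphi}F,F)=m(t)q(F)\le10\ell\|G\|^2 .$$
Therefore $|m'(t)|=2|\langle G,\varphi G\rangle|\le2\eta(20\ell+3)m(t)$ almost everywhere. It follows that $\|e^{\pm\varphi/\eta}\Pi\|\le e^{20\ell+3}$, which gives the claim. ∎

**Lemma 3.2.** *Let $Z\ge0$ be a function such that $\|\mathbb 1(Z\ge\frac14)\Pi\|$ is negligible. Let $\psi=\min(1,(3-4Z)_+)$, and assume that $\|[Q,\psi]F\|\le N^C\|\mathbb 1(Z\ge\frac14)F\|$ for all $F$. Then*
$$\|F-\psi F\|^2+q(F-\psi F)\le{\rm negl}\,\|F\|^2,\qquad F\in{\rm Ran}\,\Pi .$$
*Consequently, restricting $q$ to $\{Z<1\}$ changes its eigenvalues in $[0,10\ell]$ negligibly. If $q$ and $Z$ are translation invariant, this holds in each momentum sector.*

*Proof.* Let $\zeta=1-\psi$ and $\|F\|=1$. The vectors $\zeta F$, $Q\zeta F-\zeta QF$ and $Q\zeta^2F-\zeta^2QF$ are negligible. Moreover,
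$$\|\zeta QF\|^2=q(\zeta^2F,F)+{\rm negl}\le10\ell\|\zeta^2F\|+{\rm negl}.$$
This proves the first claim. The rest follows from the min-max principle. ∎

Our functions $Z$ will be suprema over $z\in\Lambda$ and $k\in\Lambda^*$. The quantities in these suprema have $z$-derivatives at most $N^C$ and size at most $N^C/\langle k\rangle$. Up to an error $1/100$, such a supremum is a maximum of $N^C$ terms. Thus Lemma 3.1 and a union bound will give the first hypothesis of Lemma 3.2.

### 3.2. Bounds on the local density

**Proposition 3.3.** *If $g$ is real and smooth, and $\|g\|_{C^1}+\|g\|_{L^1}\le1$, then*
$$\pm\xi(g)\le C\rho^{-1/30}(1+H_n-E_n).$$

*Proof.* Let $h=tg$ with $|t|\le\rho^{-1/2}$. Let $E_n^h$ and $\Phi=e^u$ be the ground state energy and the normalized ground state of $H_n+\sum_ih(x_i)$. We write $\mathbb E$ for the expectation with respect to $\Phi^2$. Let $\varrho_m$ be the $m$-point correlation function divided by $\rho^m$, and let $\varrho=\varrho_1$. We shall prove that
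$$\sup|\varrho-1|\le C\rho^{-1/30}.\tag{3.4}$$
Since $\partial_tE_n^h=\rho\int g\varrho$, this gives $H_n-E_n+t\rho\,\xi(g)\ge-C|t|\rho^{29/30}$. The proposition follows by taking $t=\pm\rho^{-1/2}$.

*Step 1: adding and removing particles.* For smooth $\beta\ge0$ with $\int\beta^2=1$, and for $m=1,2$, we have
$$E^h_{n+1}-E^h_n\le\int\big(|\nabla\beta|^2+\beta^2(h+v^L*\varrho)\big),\tag{3.5}$$
$$-\tfrac12\Delta\varrho_m+\int v^L(x_1-y)\varrho_{m+1}(\cdot,y)dy\le\big(E^h_n-E^h_{n-m}+m\rho^{-1/2}\big)\varrho_m,\tag{3.6}$$
$$\iint\beta(x)^2v^L(x-y)\varrho_2(x,y)\ge\langle\beta\varrho,v^L*(\beta\varrho)\rangle-\frac C\rho\int\beta^2\varrho .\tag{3.7}$$

For (3.5), use the trial function $\beta\otimes\Phi$. This is allowed because the ground state without symmetry constraint is symmetric.

For (3.6), multiply the eigenvalue equation by $\Phi$ and integrate over the last $n-m$ particles. Bound their Hamiltonian below by $E^h_{n-m}$, and drop the other non-negative terms.

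For (3.7), symmetrize and use $v\ge0$ to replace $\beta(x)^2$ by $\beta(x)\beta(y)$. Then add the diagonal terms and apply Jensen's inequality, using $\hat v\ge0$.

Take $\beta$ constant in (3.5) and (3.7), and integrate (3.6) for $m=1$. This gives
$$E^h_{n'}-E^h_{n'-1}=\hat v(0)+O(\rho^{-1/2}),\qquad|n'-n|\le1 .\tag{3.8}$$

Choose $r_0\le1/4$ such that $v\ge c$ on the ball of radius $2r_0$. Let $a_m$ be the supremum, over balls $B$ of radius $r_0$, of $\mathbb E(\rho^{-1}\#\{i:x_i\in B\})^m$. Testing (3.6) with a product of bump functions gives $a_{m+1}\le C(1+a_m)$. Since $a_1^2\le a_2$, we obtain $a_1,a_2,a_3\le C$.

*Step 2: a Bochner estimate.* Let $R=\rho^{1/6}$. Let $\beta^2$ be the periodization of $cR^{-d}(1+|x-z|^2/R^2)^{-4}$, normalized by $\int\beta^2=1$. Then
$$|\nabla^m\beta^2|\le CR^{-m}\beta^2\quad(m=1,2),\qquad|\beta(x)-\beta(y)|\le CR^{-1}\beta(x)\langle x-y\rangle^5 .$$
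Write $\langle\!\langle F_i\rangle\!\rangle=\rho^{-1}\mathbb E\sum_i\beta(x_i)^2F_i$, and put
$$I_2=\Big\langle\!\Big\langle\sum_j|\nabla_j\nabla_iu|^2\Big\rangle\!\Big\rangle,\qquad I_4=\langle\!\langle|\nabla_iu|^4\rangle\!\rangle,\qquad n_i=\frac1\rho\sum_j\langle x_i-x_j\rangle^{-4}.$$
By Step 1, $\langle\!\langle1+n_i^2\rangle\!\rangle\le C$. We integrate by parts in $I_4$, using $2\Phi^2\nabla u=\nabla\Phi^2$. This gives $I_4\le CR^{-1}I_4^{3/4}+C(I_2I_4)^{1/2}$, so that
$$I_4\le C(I_2+R^{-4}).\tag{3.9}$$

Let $\mathcal V$ be the total potential. Differentiating the equation $\Delta u+|\nabla u|^2=\mathcal V-E_n^h$ gives $\nabla\cdot(\Phi^2\nabla\nabla_iu)=\Phi^2\nabla_i\mathcal V$. We test this with $\beta(x_i)^2\nabla_iu$ and obtain
$$I_2\le CR^{-1}I_2^{1/2}I_4^{1/4}+C\rho^{-1/2}I_4^{1/4}-\frac12\iint\nabla_x\cdot\nabla_y\big(\beta(x)^2v^L(x-y)\big)\varrho_2(x,y).$$
By symmetry, the kernel $\beta(x)^2v^L(x-y)$ may be replaced by $\beta(x)\beta(y)v^L(x-y)+\frac12\gamma(x,y)$, where
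$$0\le\gamma(x,y)=(\beta(x)-\beta(y))^2v^L(x-y)\le CR^{-2}\beta(x)^2\langle x-y\rangle^{-4}.$$

The kernel $\nabla_x\cdot\nabla_y(\beta(x)\beta(y)v^L(x-y))$ is positive definite and is at most $C\beta^2$ on the diagonal. It therefore contributes at most $C/\rho$. After two integrations by parts, the contribution of $\gamma$ is
$$-\frac1{4\rho^2}\mathbb E\sum_{i\ne j}\gamma(x_i,x_j)\big(4\nabla_iu\cdot\nabla_ju+2\nabla_i\cdot\nabla_ju\big)\le CR^{-2}\big(I_4^{1/2}+I_2^{1/2}\big).$$
Here we used the Schwarz inequality and $\langle\!\langle n_i^2\rangle\!\rangle\le C$. Together with (3.9) and $\rho^{-1/2}=R^{-3}$, these estimates give $I_2+I_4\le CR^{-4}$.

*Step 3: conclusion.* Hölder's inequality gives $\int\beta^2|\nabla\varrho|^4\varrho^{-3}\le16I_4$. Regard $\varrho$ as a periodic function on $\mathbb R^d$. Then $\int_B|\nabla\varrho^{1/4}|^4\le CR^{d-4}$ for every ball $B$ of radius $R$. Since $d\le3$, Morrey's inequality and $a_1\le C$ yield
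$$\varrho\le C,\qquad|\varrho(x)-\varrho(y)|\le C(|x-y|/R)^{1/4}.$$
Now use the weight $\beta$ with $R^{1/5}$ in place of $R$. From (3.5) and (3.8) we get $\varrho(z)\ge1-CR^{-1/5}$. Testing (3.6) for $m=1$ with $\beta^2$, and using (3.7) and (3.8), we get $\varrho(z)^2\le\varrho(z)+CR^{-1/5}$. This proves (3.4). ∎

### 3.3. Polynomials in the density

Let $T_t$ denote the Fourier multiplier $e^{-te_k}$ on $\Lambda$, as well as its convolution kernel. Let $T_\infty$ be the projection onto constants. Define
$$w(x)=L^{-d}\sum_{k\ne0}\hat w(k)e^{ikx},\qquad\hat w(k)=\frac12\Big(\frac{e_k}{|k|^2}-1\Big)=\frac{\hat v(k)}{e_k+|k|^2}.$$

**Lemma 3.4.** *Put $\tau(t)=\|\nabla T_t\|_{L^1}$. Then*
$$\|T_t\|_{L^1}\le C,\qquad\int_0^\infty\tau(t)dt\le C\ell,\qquad\|\partial^\alpha\nabla w\|_{L^1}\le C_\alpha\ell .$$

*Proof.* Periodization does not increase $L^1$ norms, so we may estimate kernels on $\mathbb R^d$. Use a smooth dyadic decomposition into shells $|k|\sim\lambda$. On such a shell, $e_k$ is comparable to $\lambda\langle\lambda\rangle$ and $|\partial^\alpha e_k|\le C_\alpha\lambda^{1-|\alpha|}\langle\lambda\rangle$.

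By scaling, the corresponding piece of $e^{-te_k}$ has a kernel of $L^1$ norm at most $Ce^{-ct\lambda\langle\lambda\rangle}$. If $t\lambda\langle\lambda\rangle\le1$, the piece of $e^{-te_k}-1$ has norm at most $Ct\lambda\langle\lambda\rangle$. Summation gives the first bound.

Only shells with $\lambda\ge c/L$ contribute to a gradient on $\Lambda$. Hence $\int\tau\le C\sum_{\lambda\ge c/L}\langle\lambda\rangle^{-1}\le C\ell$. Likewise, each piece of $\partial^\alpha\nabla w$ has norm at most $C_\alpha\langle\lambda\rangle^{-1}$. ∎

For a smooth kernel $p$ on $\Lambda^j$, let $\|p\|_A$ be the sum of the moduli of its Fourier coefficients. We define the local norm
$$[p](z)=\inf\{\|\tilde p\|_A:\ \tilde p=p\text{ on }z+\square^j\},\qquad z\in\Lambda^j .$$
It has the following properties.

- We have $|p|\le[p]$ and $[p\tilde p]\le[p][\tilde p]$.
- Fixing or identifying variables does not increase it.
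- For a convolution in one variable, $[\gamma*p]\le|\gamma|*[p]$.
- It is tame in each variable. This follows from $1=\int\chi_z\,dz$ and $\|\chi\|_A\le C$.
- For $j\le2$ it is bounded by a local $H^m$ norm if $m>dj/2$.

Let $J$ be a set of variables. Put $[p]_J=\sum_\alpha[\partial^\alpha p]$, where $\partial^\alpha$ has order at most one in each variable $x_i\in\Lambda$, and order zero if $i\in J$. Finally, put
$$\|p\|_J=\sup_{t_1,\dots,t_j\ge0}\int[(T_{t_1}\otimes\dots\otimes T_{t_j})p]_J(z)\,dz .$$
The supremum makes $T_t$ a contraction in each variable.

Let $x$ stand for the variables in $J$, and $y$ for the other $m$ variables. Then
$$\Big|\int p(x,y)\,\xi^{\otimes m}(dy)\Big|\le(C|\xi|_*)^m\int[p]_J(x,z)\,dz .\tag{3.10}$$
To see this, insert $1=\int\chi_{z_i}dz_i$ for each $y_i$. Multiply $p(x,\cdot)$ by smooth cutoffs that are supported in $z_i+\square$ and equal one on the support of $\chi_{z_i}$. The Fourier coefficients $c_k$ of the result satisfy $\sum_k|c_k|\prod_i\langle k_i\rangle\le C^m[p]_J(x,z)$, and (3.10) follows.

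A *polynomial* is a finite sum $P(\xi)=\sum_j\int p_j\,\xi^{\otimes j}$ with smooth kernels. Its functional derivatives are denoted by $P'(x)$ and $P''(x,y)$, and we put $P^\sharp(x)=\nabla_x\cdot\nabla_yP''(x,y)|_{y=x}$. For $\xi=\xi_X$ we have
$$\nabla_iP=\rho^{-1}\nabla P'(x_i),\qquad\sum_i\Delta_iP=\int\xi\,\Delta P'+\rho^{-1}\int(1+\xi)P^\sharp .\tag{3.11}$$
We use the seminorms
$$\|P\|_{(0)}=\inf\sum_j\theta^j\|p_j\|_{\{1\}},\qquad\|P\|_{(1)}=\sum_jj\theta^{j-1}\|\nabla_1p_j\|_{\{1\}} .$$
The infimum is over all kernels representing $P$, symmetric or not, and a constant term contributes its modulus. In $\|P\|_{(1)}$ the kernels are symmetric.

Call $\xi$ *regular* if $1+\xi\ge0$ and $|\xi|_*\le2\theta^2$. By (3.10) and (3.2), the following holds for regular $\xi$.

- **(a)** We have $|P(\xi)|\lesssim\|P\|_{(0)}$. If all terms of $P$ have degree greater than $\ell$, then $|P(\xi)|\le{\rm negl}\,\|P\|_{(0)}$.
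- **(b)** We have $|\nabla P'|\le\mathfrak m_P$, where $\mathfrak m_P$ is tame, does not depend on $\xi$, and satisfies $\|\mathfrak m_P\|_{L^1}\le C\|P\|_{(1)}$.

Let $\mathcal D$ multiply the Fourier coefficients of a kernel by $e_{k_1}+\dots+e_{k_j}$. Let $\mathcal D^{-1}$ act on kernels as $\int_0^\infty(T_t^{\otimes j}-T_\infty^{\otimes j})dt$. Then $\mathcal D\mathcal D^{-1}P(\xi)=P(\xi)-P(\bar\xi)$.

**Lemma 3.5.** *Let $P$ and $S$ have degree at most $\ell$, and let $S$ be translation invariant. Then*
$$\Big\|\int\nabla S'\cdot\nabla P'\Big\|_{(0)}+\theta^{-1}\Big\|\int\xi\,\nabla S'\cdot\nabla P'\Big\|_{(0)}\le CL^{-d}\|S\|_{(1)}\|P\|_{(1)},$$
$$\Big\|\int(1+\xi)P^\sharp\Big\|_{(0)}\le C\ell\theta^{-1}\|P\|_{(1)},\qquad\|\mathcal D^{-1}P\|_{(1)}\le C\ell^2\theta^{-1}\|P\|_{(0)} .$$

*Proof.* In the first estimate the kernels are $\nabla_1s_i(x,y)\cdot\nabla_1p_j(x,y')$. The variable $x$ is either integrated out or taken as the first variable. A factor $T_t$ in $x$ costs a constant. The operations in the other variables act on one factor only. It remains to use submultiplicativity and the fact that $\int[\nabla_1s_i]_{\{1\}}(x,z)dz$ does not depend on $x$.

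For the second estimate, tameness bounds the integral over the diagonal $z_1=z_2$ by $C$ times the integral over both variables. Moreover, $\|\nabla_1\nabla_2p_j\|_{\{1,2\}}\le C\|\nabla_1p_j\|_{\{1\}}$.

For the third estimate we claim that
$$\|\nabla_iT_t^{\otimes j}p\|_{\{i\}}\le C\tau(t)\|p\|_{\{1\}} .$$
This is clear for $i=1$. For $i\ne1$, the first variable costs $C(1+\tau)$, the $i$th costs $C\min(1,\tau)$, and the others cost at most one. Now symmetrize, sum over $i\le j\le\ell$, and integrate over $t$. ∎

We also need the Green function $\Gamma$ of the torus, defined by $\Delta\Gamma=\delta_0-L^{-d}$. It satisfies $g-T_\infty g=\nabla\Gamma*\nabla g$ and $|\nabla\Gamma(x)|\le C|x|^{1-d}$. Splitting $\nabla\Gamma$ at $|x|=1$, we get for tame $\mathfrak m$
$$\||\nabla\Gamma|*\mathfrak m\|_{L^\infty}\le C\|\mathfrak m\|_{L^1},\qquad\||\nabla\Gamma|*\mathfrak m\|_{L^2}^2\lesssim\frac\rho{\rho_*}\|\mathfrak m\|_{L^1}^2 .\tag{3.12}$$
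Suppose that $p_j$ is symmetric and has total mean zero. Subtracting the means in one variable after another, and using $\|\nabla\Gamma\|_{L^1}\le CL$, we obtain
$$\|p_j\|_\emptyset\le CjL\|\nabla_1p_j\|_{\{1\}} .\tag{3.13}$$

### 3.4. Approximate ground state

Let $\Omega_n^0=\{X\in\Lambda^n:|\xi_X|_*<\theta^2\}$.

**Proposition 3.6.** *There is a real translation invariant polynomial $W$ of degree at most $\ell$, independent of $n$, with the following properties.*

1. *The function $\Psi=e^{-\rho W(\xi_X)}$ satisfies $H_n\Psi=(\tilde E_n+{\rm negl})\Psi$ on $\Omega_n^0$. For fixed $\ell$ and $n$, the number $\tilde E_n$ is continuous in $(N,L)$. If $n=N$, then*
$$\big|\tilde E_N-\tfrac12\hat v(0)(N-1)-E_{\rm Bog}\big|\lesssim L^d/\rho .\tag{3.14}$$
2. *There are even tame functions $\mathfrak m\ge|\nabla w|$ and $\mathfrak k$ with*
$$\|\mathfrak m\|_{L^1}+\|\mathfrak k\|_{L^\infty}\lesssim1,\qquad\|\mathfrak k\|_{L^2}^2\lesssim\rho/\rho_*,$$
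*such that for regular $\xi$ we have $|\nabla W'|\lesssim|\xi|_*$ and*
$$|\nabla_xW''(x,y)-\nabla w(x-y)|\le(|\xi|_*+\rho^{-1})\,\mathfrak m(x-y),\qquad|W''(x,y)|\le\mathfrak k(x-y).\tag{3.15}$$

*Proof.* Write $W=\frac12\langle\xi,w*\xi\rangle+S$. Using (3.11) and $|k|^2(\hat w+\hat w^2)=\hat v/2$, we find
$$\frac{H_n\Psi}\Psi=\frac{\hat v(0)n^2}{2N}-\frac{nv^L(0)}{2\rho}+\rho\big(\mathcal G(S)-\mathcal DS\big),\tag{3.16}$$
where
$$\mathcal G(S)=-\int\xi|\nabla W'|^2-\int|\nabla S'|^2+\rho^{-1}\int(1+\xi)W^\sharp .$$
The linearization of $\mathcal G$ at $S$ is
$$\mathcal JP=-2\int\xi\,\nabla W'\cdot\nabla P'-2\int\nabla S'\cdot\nabla P'+\rho^{-1}\int(1+\xi)P^\sharp .$$
A subscript $\le$ will mean that only the terms of degree at most $\ell$ are kept.

Consider translation invariant $S$ of degree at most $\ell$ with $L^{-d}\|S\|_{(1)}\le\theta^{3/2}$. By Lemma 3.4, $L^{-d}\|W\|_{(1)}\le C\theta\ell$. Lemma 3.5 then gives $L^{-d}\|\mathcal G(S)\|_{(0)}\le C\theta^3\ell^2$ and, for $P$ of degree at most $\ell$, $\|\mathcal JP\|_{(0)}\le C\theta^{3/2}\|P\|_{(1)}$. Consequently,
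$$L^{-d}\|\mathcal D^{-1}\mathcal G_\le(S)\|_{(1)}\le C\ell^4\theta^2\le\theta^{3/2},\qquad\|\mathcal D^{-1}\mathcal J_\le P\|_{(1)}\le C\ell^{-3}\|P\|_{(1)} .\tag{3.17}$$

Define $S_0=0$, $G_i=\mathcal G_\le(S_i)$ and $S_{i+1}=\mathcal D^{-1}G_i$. We take $S=S_{\ell+1}$. Then
$$\mathcal G(S)-\mathcal DS=G_\ell(\bar\xi)+(G_{\ell+1}-G_\ell)+\big(\mathcal G(S)-\mathcal G_\le(S)\big).$$
The last two terms are negligible on $\Omega_n^0$, by (3.17) and (a). We define $\tilde E_n$ as the right side of (3.16) with $G_\ell(\bar\xi)$ in the bracket. It is obtained by finitely many operations on smooth kernels. After rescaling to the unit torus, these operations are continuous in $(N,L)$.

The polynomials $S_i$ have no linear term, because a translation invariant kernel of one variable is constant. Let $y_i$ be $L^{-d}$ times the $(1)$-seminorm of the quadratic part of $S_i$. The first term of $\mathcal G$ is at least cubic, so
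$$y_{i+1}\le C\ell^2\theta^{-1}(y_i^2+\ell^2/\rho)\le y_i/2+\ell^C/\rho .$$
Thus $y_i\lesssim1/\rho$. It follows that $\big|\rho G_\ell(0)-\sum_{k\ne0}|k|^2\hat w(k)\big|\lesssim L^d/\rho$. Since $L^dv^L(0)=\sum_k\hat v(k)$, this proves (3.14).

The bound on $\nabla W'$ and the first bound in (3.15) follow from (3.10), translation invariance and $y_i\lesssim1/\rho$. The kernels of $W$ have total mean zero, so (3.13) gives $|L^{-d}\int W''(x,y)dx|\lesssim L^{1-d}$. By (3.12), we may therefore take $\mathfrak k=\ell^CL^{1-d}+2|\nabla\Gamma|*\mathfrak m$. ∎

### 3.5. Reduction to a Dirichlet form

On $L^2_{\rm s}(\Lambda^n,\Psi^2dX)$ consider the form $\mathcal E(f)=\sum_i\|\nabla_if\|^2$. If $f$ vanishes outside $\Omega_n^0$, then
$$\langle f\Psi,(H_n-\tilde E_n)f\Psi\rangle=\mathcal E(f)+{\rm negl}\,\|f\|^2 .\tag{3.18}$$

By an *observable at $z$* we mean either $W'(z)-c_*$, or the real or imaginary part of $\langle k\rangle^{-1}\xi(\chi_ze^{ikx})$. The number $c_*$ is chosen in the next lemma. After enlarging $\mathfrak m$ and $\mathfrak k$, every observable at $z$ satisfies, for $|\xi_X|_*\le\theta^2$,
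$$|\nabla_i\varphi(X)|\le\rho^{-1}\mathfrak m(x_i-z),\qquad|\varphi(X+x)-\varphi(X)|\le\rho^{-1}\mathfrak k(x-z).\tag{3.19}$$

**Lemma 3.7.** *There is a number $c_*$, independent of $n$ and $z$, such that for every observable $\varphi$ and every $f$ vanishing outside $\Omega_n^0$,*
$$|\langle f,\varphi f\rangle|\lesssim\rho_*^{-1/2}\big(\|f\|^2+\mathcal E(f)\big).$$

*Proof.* The operator associated with $\mathcal E$ is $\mathcal L=-\Delta+2\rho\nabla W\cdot\nabla$. By (3.11), it acts on polynomials as $\mathcal D-\mathcal J$.

Let $O$ be a polynomial of degree at most $\ell$ with $\|O\|_{(0)}\le N^C$. Iterate the map $P\mapsto\mathcal D^{-1}(O+\mathcal J_\le P)$ as in the preceding proof. By (3.17) and (a), we obtain polynomials $P$ and $\tilde O$ such that
$$\|P\|_{(1)}+\|\tilde O\|_{(0)}\lesssim\|O\|_{(0)},\qquad\mathcal LP=O-\tilde O(\bar\xi)+{\rm negl}\quad\text{on }\Omega_n^0 .$$
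The translates $P_y$ and $O_y$ satisfy the same equation, with the same constant $\tilde O(\bar\xi)$.

Let $\gamma$ be a signed measure of total variation at most $N^C$, and put $P_\gamma=\int P_y\,\gamma(dy)$. By (b) and (3.2),
$$\sum_i|\nabla_iP_\gamma|^2\le C\rho^{-1}\||\gamma|*\mathfrak m_P\|_{L^2}^2\quad\text{on }\Omega_n^0 .$$
Since $\langle f,(\mathcal LP_\gamma)f\rangle=\int\nabla P_\gamma\cdot\nabla|f|^2\,\Psi^2$, we obtain for $\|f\|=1$
$$\Big|\int\langle f,O_yf\rangle\gamma(dy)-\tilde O(\bar\xi)\gamma(\Lambda)\Big|\le C\rho^{-1/2}\||\gamma|*\mathfrak m_P\|_{L^2}\,\mathcal E(f)^{1/2}+{\rm negl}.$$
We apply this estimate three times.

First, let $O=\xi(g)$ be a linear observable, and let $\gamma=\delta_0-L^{-d}$. Here $\|O\|_{(0)}\le C$ and $\int O_y\gamma(dy)=\xi(g)-\bar\xi\int g$. Since $|\bar\xi|\lesssim1/\rho$, the claim follows for linear observables.

Second, let $O=\partial_aW'(0)$ and $\gamma=\partial_a\Gamma(z-\cdot)$, and sum over $a$. Here $\|O\|_{(0)}\lesssim1$ and $\gamma(\Lambda)=0$. By (3.12), this gives the required bound for $W'(z)-L^{-d}\int W'$.

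Third, let $O=W'(0)$ and $\gamma=L^{-d}$. By (3.13), $\|O\|_{(0)}\lesssim L$, so that $\||\gamma|*\mathfrak m_P\|_{L^2}^2\lesssim L^{2-d}\le\rho/\rho_*$. Put $c_*=\tilde O(0)$. Then $|\tilde O(\bar\xi)-c_*|\lesssim L\nu/N\lesssim1/\rho_*$. This gives the required bound for $L^{-d}\int W'-c_*$. ∎

With a large constant $C_1$, define
$$\epsilon=\ell^{C_1}\rho_*^{-1/2},\qquad Z(X)=\epsilon^{-1}\max\Big(|\xi_X|_*,\ \sup_z|W'(z)-c_*|\Big),\qquad\Omega_n=\{X\in\Lambda^n:Z<1\}.$$
Below, and again in Lemma 3.10, we apply Lemma 3.1 to observables with some $\eta\lesssim\rho_*^{-1/2}$ that does not depend on $C_1$. We fix $C_1$ so that $\ell^2\eta\le\epsilon/10$ in both places. For large $C_0$ we then have $\epsilon\le\theta^2/2$.

**Proposition 3.8.** *Fix a momentum sector. The $j$th eigenvalue of $H_n-\tilde E_n$ and the $j$th eigenvalue of $\mathcal E$ restricted to $\Omega_n$ differ negligibly, provided one of them is at most $9\ell$.*

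*Proof.* We have $H_n-E_n=Q^\dagger Q$ with $Q=\Phi_0\nabla\Phi_0^{-1}$, where $\Phi_0$ is the ground state. Thus $Q_t-Q=t\nabla\varphi$. For a linear observable, Proposition 3.3 gives the first condition in (3.3) with $\eta=C\rho^{-1/30}$. Applied to a bump function, it also gives $|\nabla\varphi|^2\le C\rho^{-1}(1+H_n-E_n)$, and hence the second condition.

Lemmas 3.1 and 3.2, with the function $|\xi|_*/\theta^2$, now allow us to restrict $H_n$ to $\Omega_n^0$. By (3.18) we get $E_n\ge\tilde E_n-{\rm negl}$. So all eigenvalues in question lie in the energy window of these lemmas, and we may pass to $\mathcal E$ on $\Omega_n^0$.

For this form, (3.3) holds for all observables with $\eta\lesssim\rho_*^{-1/2}$. This follows from Lemma 3.7, (3.19) and (3.2). A second application of Lemmas 3.1 and 3.2 restricts the form to $\Omega_n$. ∎

### 3.6. Quasiparticle operators

On configurations of $m$ particles we now use the measure
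$$d\mu_m=\frac{\rho^me^{2c_*m}}{m!}\Psi^2dX .$$
The prefactor does not affect the eigenvalues of $\mathcal E$. Put
$$r_x(X)=\exp\big(2c_*-2\rho W(\xi_{X+x})+2\rho W(\xi_X)\big).$$
The definitions give the following identity, which is the Georgii–Nguyen–Zessin formula [21] for these measures:
$$\int\sum_jg(x_j,X-x_j)\,d\mu_{m+1}(X)=\rho\iint g(x,Y)\,r_x(Y)\,dx\,d\mu_m(Y).\tag{3.20}$$

Call a configuration *admissible* if it arises from one with $Z<1$ by adding or removing at most three particles. By (3.19), each such step changes $Z$ by less than $1/20$. The increment of $\rho W$ in $r_x$ is an average of $W'(x)$ along the segment from $\xi_X$ to $\xi_{X+x}$. Hence Proposition 3.6 gives, on admissible configurations,
$$|r_x-1|+|\nabla_xr_x|\lesssim\rho_*^{-1/2}.\tag{3.21}$$

For $k\ne0$ put $\sigma_k=|k|^2/e_k=(1+2\hat w(k))^{-1}\le1$. On $\bigoplus_mL^2_{\rm s}(\mu_m)$ define
$$(\alpha_xf)(X)=\sqrt\rho\,f(X+x),\qquad A_k=\sqrt{\sigma_k}\,L^{-d/2}\int e^{-ikx}\alpha_x\,dx .$$
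The operators $A_k$ commute with one another, and $A_k$ lowers the momentum by $k$. By (3.20),
$$\mathcal E_0(f):=\sum_ke_k\|A_kf\|^2=\int\sum_jr_{x_j}(X-x_j)^{-1}|\nabla_jf|^2d\mu .$$
Therefore, for $f$ vanishing outside $\Omega_n$,
$$|\mathcal E_0(f)-\mathcal E(f)|\lesssim\rho_*^{-1/2}\mathcal E(f).\tag{3.22}$$

**Lemma 3.9.** *Let the functions $G_k$, $k\ne0$, vanish where $Z\ge1$. Put*
$$\Xi_l=\sum_k[A_l,A_k^\dagger]G_k-G_l,\qquad\delta_k=\min\big(\rho_*^{-1/2}\langle k\rangle^2,\ \rho_*^{-1/6}\big).$$
*Then*
$$\sum_le_l\|\Xi_l\|^2\lesssim\sum_k\frac{\delta_k^2e_k}{\langle k\rangle^2}\Big((1+e_k)\|G_k\|^2+\mathcal E_0(G_k)\Big).$$

*Proof.* Put $V_y=L^{-d/2}\sum_k\sqrt{\sigma_k}e^{iky}G_k$, and
$$\|V\|_m^2=\sum_k\langle k\rangle^{2m}\sigma_k\|G_k\|^2,\qquad|V|_m^2=\sum_k\langle k\rangle^{2m}\sigma_k\,\mathcal E_0(G_k).$$
By (3.20),
$$\sum_k(A_k^\dagger G_k)(X)=\rho^{-1/2}\sum_j(r_{x_j}^{-1}V_{x_j})(X-x_j).$$
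Consequently, $\mathcal C_x:=\sum_k[\alpha_x,A_k^\dagger]G_k$ is given by
$$\mathcal C_x(X)=r_x(X)^{-1}V_x(X)+\frac1\rho\sum_j\Theta(x,x_j;X-x_j)\,V_{x_j}(X-x_j+x),$$
where $\Theta(x,y;Y)=\rho\big(r_y(Y+x)^{-1}-r_y(Y)^{-1}\big)$. Since $e_l\sigma_l=|l|^2$, Parseval's identity gives
$$\sum_le_l\|\Xi_l\|^2=\big\|\nabla_x(\mathcal C-V-2w*V)\big\|^2_{L^2(dx\,d\mu)} .\tag{3.23}$$

Express the second differences of $W$ as integrals of $W''$. By (3.15) and (3.21), on the configurations that contribute,
$$|\Theta|\le C\mathfrak k(x-y),\qquad|\nabla_x\Theta-2\nabla w(x-y)|\lesssim\rho_*^{-1/2}\mathfrak m(x-y).$$
Let $\mathfrak n$ be tame, and let $g(x,y;Y)$ vanish unless $Z(Y+x')<1$ for some $x'$. The Schwarz inequality, (3.2) and (3.20) give
$$\Big\|\frac1\rho\sum_j\mathfrak n(x-x_j)^{1/2}g(x,x_j;X-x_j)\Big\|^2\le C\|\mathfrak n\|_{L^1}\iiint|g|^2dx\,dy\,d\mu(Y).\tag{3.24}$$
Similarly, (3.20) and (3.2) give
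$$\iiint\mathfrak m(x-y)|V_y(Y+x)|^2dx\,dy\,d\mu(Y)\lesssim\|V\|_0^2 .\tag{3.25}$$

The function in (3.23) is the sum of four terms.

(i) The term $\nabla_x((r_x^{-1}-1)V_x)$ has norm $\lesssim\rho_*^{-1/2}\|V\|_1$, by (3.21).

(ii) In the second term the derivative falls on $V_{x_j}(X-x_j+x)$. We use (3.24) with $\mathfrak n=\mathfrak k^2$. Since $\iiint|\nabla_xV_y(Y+x)|^2=\rho^{-1}|V|_0^2$, its norm is $\lesssim\rho_*^{-1/2}|V|_0$.

(iii) The term containing $\nabla_x\Theta-2\nabla w$ has norm $\lesssim\rho_*^{-1/2}\|V\|_0$, by (3.24) and (3.25).

(iv) The last term is
$$\frac2\rho\sum_j\nabla w(x-x_j)V_{x_j}(X-x_j+x)-2\int\nabla w(x-y)V_y(X)dy .$$
By (3.24), (3.25) and Young's inequality, its norm is $\lesssim\|V\|_0$.

We need a second bound on (iv). If $g(y,x)$ has mean zero in $x$, then the Schwarz inequality in Fourier space gives, for every $a\in\Lambda$,
$$\int|g(y,y+a)|^2dy\le C\sup_p\Big(L^{-d}\sum_{k\ne0}\frac1{|k|^2\langle p-k\rangle^4}\Big)\|\nabla_xg\|_{H^2_yL^2_x}^2\lesssim\frac\rho{\rho_*}\|\nabla_xg\|_{H^2_yL^2_x}^2 .$$
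Apply this to $V_y(Y+x)$ minus its mean in $x$. We obtain
$$\iiint\mathfrak m(x-y)|V_y(Y+x)-V_y(Y+y)|^2dx\,dy\,d\mu(Y)\lesssim\rho_*^{-1}|V|_2^2 .$$
By (3.24), we may therefore replace $V_{x_j}(X-x_j+x)$ by $V_{x_j}(X)$ in (iv), at a cost $\lesssim\rho_*^{-1/2}|V|_2$.

What remains is $2\xi_X\big(\nabla w(x-\cdot)V_\cdot(X)\big)$. By (3.10), this is at most
$$C\epsilon\int[\nabla w]_\emptyset(x-z)\,[V_\cdot(X)]_\emptyset(z)\,dz .$$
For $d\le3$ we have $\int[g]_\emptyset^2\le C\|g\|_{H^3}^2$. By Young's inequality, the norm of the remainder is $\lesssim\rho_*^{-1/2}\|V\|_3$.

We have shown that the norm in (3.23) is bounded, up to a power of $\ell$, by each of
$$\rho_*^{-1/2}\big(\|V\|_3+|V|_2\big)\qquad\text{and}\qquad\|V\|_0+\rho_*^{-1/2}\big(\|V\|_1+|V|_0\big).$$
Use the first bound for the modes with $\langle k\rangle\le\rho_*^{1/6}$, and the second for the others. Since $\sigma_k\le Ce_k\langle k\rangle^{-2}$, the lemma follows. ∎

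### 3.7. Doubled space

We now adjoin the Fock space $\mathcal F=\bigoplus_m\mathcal F_m$, with number operator $\mathcal N_b$. For $0\le s\le\pi/2$ put
$$B_k=\cos s\;b_k-\sin s\;A_k,\qquad M=8\ell,$$
$$q_s(F)=\sum_ke_k\big(\|A_kF\|^2+\|b_kF\|^2\big)+M\sum_k\|B_kF\|^2 .$$
For integer $N$, we restrict $q_s$ to
$$\mathcal K=\bigoplus_{0\le m<\nu}L^2_{\rm s}(\Omega_{N-m},\mu_{N-m})\otimes\mathcal F_m .$$
For vectors supported on admissible configurations with $\mathcal N_b\le\nu$, formula (3.20) gives
$$\sum_k\|B_kF\|^2\le CN\|F\|^2,\qquad\Big\|\sum_kB_k^\dagger G_k\Big\|^2\le CN\sum_k\|G_k\|^2 .\tag{3.26}$$
Thus the $s$-dependent part of $q_s$ is bounded. The form $q_s$ has discrete spectrum and conserves the total momentum.

We also consider, for real $N$, the forms
$$\tilde q_n(f)=\sum_k(e_k+M)\|A_kf\|^2,$$
restricted to $\Omega_n$. These are given by the formula for $q_{\pi/2}$ with $\mathcal F$ in its vacuum state, so that $B_k=-A_k$.

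**Lemma 3.10.** *Let $q$ be $q_s$ or $\tilde q_n$, and let $F$ be a normalized eigenvector with eigenvalue $\lambda\le4\ell$. Then*
$$\sum_ke_k^{-1}\|B_kF\|^2\lesssim\rho_*^{-1}\lambda+{\rm negl},\tag{3.27}$$
$$\sum_k(e_k+M)\|B_kF\|^2\lesssim\rho_*^{-1/3}\lambda+{\rm negl}.\tag{3.28}$$

*Proof. Step 1: localization.* Write $q=\|Q\,\cdot\|^2$, where the components of $Q$ are $r_{x_j}(X-x_j)^{-1/2}\nabla_j$, $H_b^{1/2}$ and $M^{1/2}B_k$.

For an observable $\varphi$, the first condition in (3.3) follows from Lemma 3.7 and (3.22). Conjugation by $e^{t\varphi}$ adds $t\nabla_j\varphi$ to $\nabla_j$, and multiplies $\alpha_x$ by $e^{t(\varphi(X+x)-\varphi(X))}$. By (3.19), (3.20) and (3.2),
$$\|(Q_t-Q)G\|\lesssim|t|\rho_*^{-1/2}\|G\|,\qquad|t|\le\rho_*^{1/2}.$$
So (3.3) holds with $\eta\lesssim\rho_*^{-1/2}$.

For $\varphi=\mathcal N_b$, conjugation only multiplies $b_k$ by $e^t$. Since $\mathcal N_b\le CLH_b$, (3.3) holds with $\eta=C\ell L$.

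We can now apply Lemmas 3.1 and 3.2 with the function $\max(Z,\mathcal N_b/\nu)$. They give a vector $\tilde F=\psi F$ that is supported where this function is at most $3/4$. Moreover, $F-\tilde F$ is negligible in the form norm.

*Step 2: a commutator identity.* Let $0\le\omega_k\le CL$, and put
$$G_k=\omega_kB_k\tilde F,\qquad U=\sum_kB_k^\dagger G_k .$$
These vectors are supported where $Z<1$ and $\mathcal N_b<\nu$. With $\Xi_l$ as in Lemma 3.9,
$$A_lU=\sum_kB_k^\dagger A_lG_k-\sin s\,(G_l+\Xi_l),\qquad b_lU=\sum_kB_k^\dagger b_lG_k+\cos s\;G_l .\tag{3.29}$$
Since $B_k$ commutes with $A_l$ and $b_l$, (3.26) gives $\sum_kq(B_k\tilde F)\le CNq(\tilde F)$. Here $q(B_k\tilde F)$ is defined by the same formula as $q$.

Together with (3.29) and Lemma 3.9, this shows that $U$ belongs to the form domain and that $\|U\|^2+q(U)\le N^C$. Hence $q(U,\tilde F)=\lambda\langle U,\tilde F\rangle+{\rm negl}$. Inserting (3.29), we find that
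$$D:=\sum_k\omega_k\Big(q(B_k\tilde F)+(e_k+M-\lambda)\|B_k\tilde F\|^2\Big)$$
satisfies
$$D=\sum_l\big\langle\Xi_l,\ \sin s\;e_lA_l\tilde F-M\sin^2s\;B_l\tilde F\big\rangle+{\rm negl}.$$

Put $D_0=\sum_ke_k^{-1}\|B_k\tilde F\|^2$ and $\gamma=\sup_k\delta_k^2e_k\omega_k\langle k\rangle^{-2}$. Since $\lambda\le M/2$, Lemma 3.9 gives $\sum_le_l\|\Xi_l\|^2\lesssim\gamma D$. The Schwarz inequality then yields
$$D\lesssim\gamma(\lambda+D_0)+{\rm negl}.$$

First choose $\omega_k=e_k^{-1}(e_k+M)^{-1}$. Then $\gamma\le C/\rho_*$ and $D\ge D_0/2$. The term $D_0$ on the right can be absorbed, which proves (3.27). Next choose $\omega_k=1$. Then $\gamma\le C\rho_*^{-1/3}$, and (3.28) follows. ∎

**Lemma 3.11.** *Assume that $\rho_*\ge2\ell^{C_0}$ and $N-\nu\le n\le N$. Then $\tilde q_n$ has exactly one eigenvalue in $[0,4\ell]$, counted with multiplicity. This eigenvalue is negligible and has momentum zero. Moreover, $E_n=\tilde E_n+{\rm negl}$.*

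*Proof.* We first assume only (3.1) and $|n-N|\le\nu$. For $\tilde q_n$, the left side of (3.28) equals $\lambda$. So every eigenvalue in $[0,4\ell]$ is negligible. Let $m_0$ be the number of these eigenvalues.

Since $e_k\ge c/L$, we have $\mathcal E_0\le\tilde q_n\le CML\,\mathcal E_0$. By (3.22) and Proposition 3.8, the operator $H_n-\tilde E_n$ has $m_0$ negligible eigenvalues. All its other eigenvalues are at least $c/L$, where we may take $c\le1$.

Now keep $\ell$ and $n$ fixed. Decrease $N$ continuously to $n$, and then decrease $L$ continuously to $1$. The conditions (3.1) and $|n-N|\le\nu$ hold along this path. The eigenvalues of $H_n-\tilde E_n$ move continuously and never equal $c/(2L)$. Hence $m_0$ is constant along the path. At the end of the path, (2.2) and (3.14) show that $m_0=1$.

Complex conjugation preserves $\tilde q_n$ and reverses the momentum. So the simple lowest eigenvalue has momentum zero. ∎

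### 3.8. Proof of Theorem 2.1

Take $\ell=\lceil\kappa+\log N\rceil$. If $C_*$ is large, the assumption $\delta\le1$ implies $\rho_*\ge2\ell^{C_0}$. It also implies $\ell\ge C_0$, because $N\ge\rho_*\ge4^{C_*}$. Part 1 now follows from Lemma 3.11 and (3.14).

For part 2, fix a momentum sector and let $\lambda_j(s)$ be the $j$th eigenvalue of $q_s$ in it. This is a Lipschitz function of $s$. At a point of differentiability, the Hellmann–Feynman formula gives
$$\lambda_j'(s)=2M\,{\rm Re}\sum_k\langle(\partial_sB_k)F,B_kF\rangle,$$
where $F$ is a normalized eigenvector. We have $\sum_ke_k\|(\partial_sB_k)F\|^2\le\lambda_j(s)$. The Schwarz inequality and (3.27) therefore yield
$$|\lambda_j'(s)|\lesssim\rho_*^{-1/2}\lambda_j(s)+{\rm negl}\qquad\text{as long as }\lambda_j(s)\le4\ell .$$
Suppose that one of $\lambda_j(0)$ and $\lambda_j(\pi/2)$ is at most $2\ell$. By Gronwall's inequality, they agree up to a relative error $\lesssim\rho_*^{-1/2}$ and a negligible absolute error. It remains to identify the two endpoints.

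At $s=0$ we have $q_0=\mathcal E_0+H_b+M\mathcal N_b$. Its eigenvalues below $M$ are those of $\mathcal E_0$ on $\Omega_N$. By (3.22), Proposition 3.8 and Lemma 3.11, they agree with those of $H_N-E_N$, up to errors of the same kind.

At $s=\pi/2$ the form is the direct sum over $m$ of $\tilde q_{N-m}+H_b|_{\mathcal F_m}$. An eigenvector of $H_b$ with energy at most $4\ell$ contains at most $C\ell L<\nu$ quasiparticles. By Lemma 3.11, the eigenvalues of $q_{\pi/2}$ below $3\ell$ are therefore those of $H_b$, up to negligible errors. Their momenta and multiplicities are the same.

Finally, $K^j_{\rm Bog}(p)\ge c/L$. So all negligible errors can be absorbed into the relative error $\delta$. ∎

### 3.9. Proof of Corollary 2.2

Choose $a>0$ with $aC_*<\frac12-\alpha$, and put $\kappa=\rho^a$. For large $\rho$ we have $\kappa+\log N\le5\rho^a$, so that $\delta\le\rho^{-\alpha}$. This gives part 1.

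The triangle inequality gives $K^1_{\rm Bog}(p)\ge c_{\rm Bog}|p|$. Part 2 therefore follows from part 1.

The gap of $H_b$ is $\min_{k\in\Lambda^*\setminus\{0\}}e_k$. This minimum is attained at some $|k|\le C/L$, where $e_k=|k|\sqrt{2\hat v(0)}\,(1+O(L^{-2}))$. Part 3 now follows from part 1 as well. ∎

## 4. Summary and outlook

We have shown that the Bogoliubov approximation gives every low excitation energy of (2.1) with a small relative error. For $d=2,3$ the side of the box may be as large as $\exp(\rho^a)$. For $d=1$ the range of volumes is optimal up to logarithms.

The limit $L\to\infty$ at fixed $\rho$ is not covered. Proposition 3.3 is uniform in $L$, but the later steps are not. Lemma 3.4 loses a factor $\log L$, and we require the density to be nearly constant in the whole box. In the thermodynamic limit, rare regions of atypical density do occur, and they would have to be treated locally.

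## References

1. S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton University Press, 1982.
2. D. Bakry, M. Émery, Diffusions hypercontractives, *Séminaire de Probabilités XIX*, Lecture Notes in Math. 1123, 1985.
3. C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, Bogoliubov theory in the Gross–Pitaevskii limit, *Acta Math.* 222 (2019).
4. N. N. Bogoliubov, On the theory of superfluidity, *J. Phys. (USSR)* 11 (1947).
5. N. N. Bogoliubov, D. N. Zubarev, The wave function of the lowest state of a system of interacting Bose particles, *Sov. Phys. JETP* 1 (1955).
6. L. Boßmann, S. Petrat, R. Seiringer, Asymptotic expansion of low-energy excitations for weakly interacting bosons, *Forum Math. Sigma* 9 (2021).
7. A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, *J. Funct. Anal.* 232 (2006).
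8. C. Brennecke, M. Caporaletti, B. Schlein, Excitation spectrum of Bose gases beyond the Gross–Pitaevskii regime, *Rev. Math. Phys.* 34 (2022).
9. H. D. Cornean, J. Dereziński, P. Ziń, On the infimum of the energy-momentum spectrum of a homogeneous Bose gas, *J. Math. Phys.* 50 (2009).
10. J. Dereziński, M. Napiórkowski, Excitation spectrum of interacting bosons in the mean-field infinite-volume limit, *Ann. Henri Poincaré* 15 (2014), 2409–2439.
11. J. Dereziński, L. Pettinari, Phonon dispersion relation in weakly coupled Bose gas beyond Bogoliubov approximation, arXiv:2610.27810.
12. D. Ferretti, Locally uniform-in-time control for the effective dynamics of weakly interacting bosons in the iterated high-density thermodynamic limit, arXiv:2612.11427.
13. A. Giuliani, R. Seiringer, The ground state energy of the weakly interacting Bose gas at high density, *J. Stat. Phys.* 135 (2009).
14. P. Grech, R. Seiringer, The excitation spectrum for weakly interacting bosons in a trap, *Commun. Math. Phys.* 322 (2013).
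15. Y.-H. Kim, E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, *Math. Ann.* 354 (2012).
16. J. R. Kirkwood, L. E. Thomas, Expansions and phase transitions for the ground state of quantum Ising lattice systems, *Commun. Math. Phys.* 88 (1983).
17. M. Ledoux, *The Concentration of Measure Phenomenon*, American Mathematical Society, 2001.
18. M. Lewin, P. T. Nam, S. Serfaty, J. P. Solovej, Bogoliubov spectrum of interacting Bose gases, *Comm. Pure Appl. Math.* 68 (2015).
19. E. Milman, Spectral estimates, contractions and hypercontractivity, *J. Spectr. Theory* 8 (2018).
20. M. Napiórkowski, *Excitation spectrum and quasiparticles in quantum gases. A rigorous approach*, Ph.D. thesis, University of Warsaw, arXiv:1409.0635.
21. X. X. Nguyen, H. Zessin, Integral and differential characterizations of the Gibbs process, *Math. Nachr.* 88 (1979).
22. OpenAI, *Ground-state condensation in the dilute hard-sphere gas* and *Quantum depletion for fixed bounded repulsive potentials*, preprints (2026), github.com/openai/math.
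23. A. Pizzo, Bose particles in a box III. A convergent expansion of the ground state of the Hamiltonian in the mean field limiting regime, arXiv:1511.07026.
24. R. Seiringer, The excitation spectrum for weakly interacting bosons, *Commun. Math. Phys.* 306 (2011).
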